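\documentclass{amsart}

\usepackage{amsfonts,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem:main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\pos}{pos}
\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Convex cocompact groups have small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that convex cocompact subgroups of the genus $g$ mapping class group have virtual cohomological dimension at most $C(\log g)^7$, and that above this degree the Gromov seminorm of every purely pseudo-Anosov subgroup vanishes.
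\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an orientable surface of finite type whose Teichm\"uller space has complex dimension $\xi(S)\ge 2$. Farb and Mosher \cite{FM} call a subgroup $G<\Mod(S)$ {\em convex cocompact} if it has a quasi-convex orbit in Teichm\"uller space. Equivalently, $G$ is finitely generated and its orbit map to the curve graph $\CC(S)$ is a quasi-isometric embedding \cite{KL,Ham}. For closed $S$, these are the subgroups whose extensions by $\pi_1(S)$ are hyperbolic \cite{FM,Ham}. Bestvina, Bromberg, Kent, and Leininger \cite{BBKL} proved that they are also exactly the finitely generated, undistorted subgroups which are {\em purely pseudo-Anosov}, that is, in which all elements of infinite order are pseudo-Anosov.

These theorems tell us how to recognize a convex cocompact group, but say little about which groups occur. Farb and Mosher asked whether they are all virtually free. Reid \cite{Reid} and Leininger--Schleimer \cite{LS} asked about fundamental groups of hyperbolic $n$--manifolds, and Kent and Leininger \cite{KL2} have constructed purely pseudo-Anosov closed surface groups. Behind all of this lies the following question.

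\begin{question}
How large can the dimension of a convex cocompact, or purely pseudo-Anosov, subgroup of $\Mod(S)$ be?
\end{question}

The upper bounds known to us are inherited from an ambient space, and are linear in $\xi(S)$. For closed $S$ of genus $g$, the virtual cohomological dimension of $\Mod(S)$ is $4g-5$ \cite{Harer}, and Bestvina and Bromberg \cite{BB} gave a linear bound on the asymptotic dimension of $\CC(S)$. The ambient dimension really is linear: Gabai \cite{Gabai} showed that the boundary of $\CC(S)$ has dimension $\xi(S)-1$ when $S$ is a punctured sphere. We show that a subgroup can use almost none of this room.

\begin{theorem:main}
There is a universal constant $C$ such that the following hold for every $S$ and every $G<\Mod(S)$.
\begin{enumerate}
\item If $G$ is convex cocompact, then $\vcd(G)\le C(\log\xi(S))^7$.
\item If $G$ is purely pseudo-Anosov, then the Gromov $\ell^1$--seminorm vanishes on $H_d(G;\R)$ for all $d>C(\log \xi(S))^7$.
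\end{enumerate}
\end{theorem:main}

Part (2) requires neither finite generation nor any control on distortion. We make no claim that the exponent $7$ is optimal, and we construct no new examples. Part (1) has a consequence in which mapping class groups do not appear. Here and below, $C$ denotes a universal constant whose value may change.

\begin{corollary}
If a torsion free hyperbolic group has a normal subgroup isomorphic to the fundamental group of a closed surface of genus $g\ge2$, then its cohomological dimension is at most $C(\log g)^7$. In particular, this bounds the dimension of any closed aspherical manifold with hyperbolic fundamental group which is a bundle with fiber of genus $g$.
\end{corollary}

\begin{proof}
After passing to a subgroup of index at most two, the quotient maps to $\Mod(S)$ with finite kernel and convex cocompact image \cite{FM}. The kernel is isomorphic to the centralizer of the surface group, and so is trivial. Now apply part (1), subadditivity of dimension, and Serre's theorem on finite index subgroups \cite[Chapter VIII]{Brown}.
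\end{proof}

Applying part (2) to a fundamental class gives the following.

\begin{corollary}
Let $B$ be a closed aspherical $n$--manifold with positive simplicial volume, for instance a hyperbolic one. If $\pi_1(B)$ embeds in $\Mod(S)$ as a purely pseudo-Anosov subgroup, then $\xi(S)\ge\exp(n^{1/7}/C)$.
\end{corollary}

\noindent{\bf Outline.}
A torsion free, purely pseudo-Anosov group acts freely on curves, so its homology can be computed using simplices whose vertices are curves. To a point $t$ of such a $d$--simplex we assign a new probability measure on curves, whose derivative in $t$ is bounded by a power of $\log g$. This is Proposition~\ref{P:selection} (Stable Selection). When $d$ is larger than a suitable power of $\log g$, the assignment shrinks $d$--dimensional volume, and the Main Theorem follows by iterating it.

To construct the measure, we attach a maximal lamination to each vertex and think of $t$ as a weighted electorate. Curves receive scores which are Lipschitz functions of $t$. If some curve scores well, and only $N$ curves come close to the best score, then we can choose among them with derivative $O(\log N)$.

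There are two kinds of candidates. The first are loops of $O(\log g)$ steps, each step approved by a definite fraction of the laminations. Proposition~\ref{P:loops} (Short Loops) says that these exist, and that there are few of them unless the laminations disagree in one of two specific ways. Either they twist by very different amounts about some curve, or many of them run together for a long time while many others cross them repeatedly. We call the second configuration a {\em ladder}. The candidates of the second kind come from short lists attached to triples of vertices. They include the twisting curves, and Proposition~\ref{P:ladder} (Ladders) shows that a ladder also puts one and the same curve on a definite fraction of the lists.

Several of the tools are borrowed. Shrinking a cycle in a space of measures goes back to Gromov \cite{Gromov} and Besson--Courtois--Gallot \cite{BCG}. We turn scores into measures by a variant of the exponential mechanism of McSherry--Talwar \cite{MT}, and measures into integral chains by the exponential clocks of \cite{BNS}. The polynomial counts of words are in the spirit of Birman--Series \cite{BS}, and Lemma~\ref{L:nesting} is a form of the nesting argument of Masur--Minsky \cite{MM}.

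\section{Preliminaries}

Until Section~\ref{S:proof}, $S$ is a closed hyperbolic surface of genus $g$, the group $\pi=\pi_1(S)$ acts on $\mathbb H^2\cup S^1$, and $q=12g$. Curves and multicurves are simple and geodesic. We write $d_S$ for distance in $\CC(S)$ and $d_w$ for projection distance in the annulus about $w$. A {\em bicorn} of two curves is an essential simple closed curve made from one arc of each. The constants in the next statement do not depend on $g$; see \cite{PS,Hempel} for (i), \cite{PS} for (ii), and \cite{Webb,Behrstock,Mangahas} for (iii).

\begin{proposition}[Uniform Geometry]\label{P:uniform}
There are universal constants $C$ and $M$ such that the following hold.
\begin{enumerate}[(i)]
\item $\CC(S)$ is $C$--hyperbolic, and $d_S(\alpha,\beta)\le 2\log_2 i(\alpha,\beta)+2$ if $\alpha,\beta$ intersect.
\item Every bicorn of $\alpha$ and $\beta$ lies within $C$ of a geodesic from $\alpha$ to $\beta$.
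\item If multicurves $\mu,\mu'$ satisfy $d_w(\mu,\mu')\ge M$, then $w$ lies within $1$ of a geodesic between components of $\mu$ and $\mu'$. If $w,w'$ cross and $\mu$ crosses both, then $\min\{d_w(\mu,w'),d_{w'}(\mu,w)\}<M/2$.
\end{enumerate}
\end{proposition}

A {\em line} is a complete geodesic in $\mathbb H^2$. A {\em segment} $[e,e']$ is an ordered pair of lines with disjoint closures. A line {\em traverses} the segment if it crosses $e$ and $e'$. It {\em splits} the segment if its closure misses theirs and separates them. We write $[e,e']\subset[f,f']$ if $f,e,e',f'$ are nested in this order, allowing $f=e$ and $e'=f'$. A multicurve or lamination traverses or splits a segment if one of its lifted leaves does; it cannot do both. These notions depend only on circular order, and so are natural under $\Mod(S)$. A {\em copy} of a segment is a translate by $\pi$, and a {\em reversed copy} is a copy of $[e',e]$.

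Fix a multicurve $T$. A {\em word}, or {\em $T$--word}, is a sequence of at least two lifts of $T$ crossed consecutively by some line. So it is an oriented path in the tree dual to $T$, and we call the lifts its {\em edges}. We write $|u|$ for the number of edges of $u$, and identify $u$ with the segment given by its first and last edges. Subwords are {\em disjoint} if they share no edge. An element of $\pi$ fixing two edges is trivial; in particular, no word is a reversed copy of itself. We call $\rho\in\pi$ a {\em period} of $u$ of length $p$, where $1\le p\le |u|-2$, if it takes the $i$th edge to the $(i+p)$th whenever both exist. The axis of $\rho$ then traverses $u$.

\begin{lemma}[Periods]\label{L:periods}
Periods of $u$ of lengths $p,p'$ with $p+p'+2\le|u|$ commute. If a multicurve traverses $u$, and $\rho$ is a period of length $p\le|u|/6$, then $\rho$ is a power of an element representing a simple closed curve.
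\end{lemma}

\begin{proof}
The two products of the periods agree on the first two edges, which proves the first claim. For the second, suppose the axis $A$ of $\rho$ crosses a translate $\delta A$. By the first claim, the two lines cross at most $2p+1$ common edges. Extend this common part, which may be empty, by the preceding and following edges along $A$, and do the same along $\delta A$. Lines traversing the two resulting words must cross. But up to reversal both words have copies in $u$, so the multicurve traverses both, a contradiction.
\end{proof}

The first claim also shows that distinct lifts of finitely many given curves cross a bounded number of common edges.

Let $\mu$ be another multicurve. A {\em $\mu$--word} is a $T$--word traversed by $\mu$. It is {\em left special} if it can be extended by one edge on the left to a $\mu$--word in more than one way, and {\em right special} is defined similarly. A {\em return word} to $c$ is a $\mu$--word which begins with $c$, ends with a second copy of $c$, and contains no others.

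The lifts of $\mu$ traversing a word $u$ cross any edge $e$ of $u$ consecutively, and span an arc $J_u\subset e$. Any line which meets $J_u$ and crosses no lift of $\mu$ traverses $u$. The arc $J_u$ embeds in $S$: if it met $\delta J_u$, then some lift would traverse both $u$ and $\delta u$, with $e$ in the same position, forcing $\delta=1$.

\begin{lemma}[Counting Words]\label{L:words}
\
\begin{enumerate}[(i)]
\item There are at most $q$ $\mu$--words, called {\em spikes}, such that every left special word has a copy which is a prefix of a spike.
\item Given $c$, at most $2q^2$ words beginning with $c$ are either return words to $c$, or right special words containing no other copy of $c$.
\item Given $2q$ disjoint subwords of a $\mu$--word $v$, one of them, or its reverse, has two distinct copies in $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Disjoint essential arcs in $S$ cut along $T$ fall into fewer than $6g$ parallel classes. A {\em gap} is an arc of $T$ between consecutive points of $\mu$, together with a side on which the two arcs of $\mu$ do not cobound a rectangle. There are at most $q$ gaps. Two consecutive lifts traversing $u$ have the same preceding edge unless they bound a gap. Take as spikes the longest words which start at a gap and are traversed by both lifts bounding it. This proves (i). Since $J_u$ embeds, it also shows that a word has at most $q+1$ one-edge extensions on either side.

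By (i), right special words are suffixes of $q$ fixed words, up to translation. If one word beginning with $c$ has a copy which is a proper suffix of another, the latter contains a second copy of $c$. So there are at most $q$ right special words as in (ii). These are the branch points of a finite tree whose leaves are the return words, so there are at most $q^2+1$ return words.

For (iii), realize $v$ by an embedded arc in $S$; if it wraps around a component of $\mu$, perturb it to a spiral. Cut the arc along $T$. Fewer than $2q$ of the pieces fail to have two parallel pieces on each side. One of the given subwords therefore runs alongside two other portions of the arc, and two of these three portions have the same direction.
\end{proof}

\begin{lemma}[Bicorns]\label{L:bicorn}
Suppose a lift $\ell$ of $\mu$ traverses a word $v$ which begins with $u$, ends with $\delta u$ or its reverse for some $\delta\neq1$, and contains no other copy or reversed copy of $u$. Then $\delta$ represents a component of $\mu$, or a bicorn of components of $\mu$ and $T$. The $T$--side of this bicorn lifts to the subarc of $J_u$ between $\ell$ and $\delta^{-1}\ell$.
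\end{lemma}

\begin{proof}
Take $J_u$ in a central edge $e$ of $u$. Follow $\ell$ from $e$ to $\delta e$ and close up along $J_u$. If the interior of this arc of $\ell$ met a translate of $J_u$, there would be another copy or reversed copy of $u$ in $v$. So the loop is embedded.
\end{proof}

The last lemma of this section will keep the curves we choose close to the simplex they come from.

\begin{lemma}[Polygons]\label{L:polygon}
Let $T$ and $\beta$ be curves. Suppose the edges crossed by a lift of $\beta$ are covered, modulo its stabilizer, by $r$ words or single edges, and that each of these words is traversed by a curve within distance $D$ of $T$. Then $d_S(\beta,T)\le D+C\log(rg)$.
\end{lemma}

\begin{proof}
Let $I=i(\beta,T)$. By Proposition~\ref{P:uniform}(i) we may assume that $m=\lfloor I/2qr\rfloor$ is at least $100$. There is a word $W$ with $2qm$ edges traversed by both $\beta$ and a curve $\mu$ with $d_S(\mu,T)\le D$.

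Suppose first that no $m$--edge subword of $W$ has a period of length at most $m/10$. By Lemma~\ref{L:words}(iii), some $m$--edge word $u$ has two copies in $W$, so we can find $v\subset W$ and $\delta$ as in Lemma~\ref{L:bicorn}. Suppose instead that an $m$--edge subword $v$ has such a period. Let $\delta$ be its shortest period, of length $p$, and let $u$ be the prefix of $v$ with $m-p$ edges. By Lemma~\ref{L:periods}, every period of $u$ of length at most $m/10$ is a power of $\delta$. Since also no word is a reversed copy of itself, Lemma~\ref{L:bicorn} applies in this case too.

Let $b$ be the curve represented by $\delta$. Applying Lemma~\ref{L:bicorn} to $\mu$ gives $d_S(b,T)\le D+C$. Applying it to a lift $\ell$ of $\beta$ shows that $i(b,\beta)$ exceeds by at most one the number of lifts of $\beta$ crossing $J_u$ strictly between $\ell$ and $\delta^{-1}\ell$. These lifts all traverse $u$. If there are more than $20I/m+2$ of them, then two differ by a period of $u$ of length at most $m/10$. This is excluded in the first case. In the second case the period is some $\delta^k$, which is impossible because $\ell,\delta^{-1}\ell,\dots,\delta^{-k-1}\ell$ cross the first edge of $u$ in this order. So $i(b,\beta)\le Cqr$, and the lemma follows.
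\end{proof}

\section{Listing boundary curves}

Let $w\in\pi$ be nontrivial, and let $u$ be a segment with a copy traversed by the axis of $w$. Define
\[ H(w,u)=\langle\,\delta'\delta^{-1}\mid \text{the axis of $w$ traverses $\delta u$ and $\delta' u$}\,\rangle .\]
This is a finitely generated group containing $w$. Let $F(w,u)$ be the smallest connected essential subsurface whose fundamental group contains a conjugate of $H(w,u)$. If $u'\subset u$, then $F(w,u)\subset F(w,u')$. A strictly increasing chain of connected essential subsurfaces has fewer than $q$ terms, since the sum of the genus and $|\chi|$ increases along it.

\begin{lemma}[Nesting]\label{L:nesting}
Let $u\subset U$ be words, let $v$ be a word beginning with $U$ and ending with $wU\ne U$, and suppose $F(w,u)=S$. If multicurves $\mu$ and $\mu'$ do not cross and $\mu$ traverses $v$, then $\mu'$ traverses $u$.
\end{lemma}

\begin{proof}
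Let $\ell$ be a lift of $\mu$ traversing $v$. Form the union of all lifts of $\mu$ and all translates of $J_u$, and let $Y$ be the component containing $\ell$. It contains every $w^k\ell$. Each translate of $u$ traversed by the axis of $w$ lies in some $w^kv$, because consecutive translates of $v$ overlap in a copy of $U$. So $Y$ is invariant under $H(w,u)$. As $F(w,u)=S$, the set $Y$ has points on both sides of some lift of $\mu'$. This lift meets a translate of $J_u$, and hence traverses a copy of $u$.
\end{proof}

The number of subsurfaces $F(w,u)$ arising from $\mu$--words is not bounded in terms of $g$. It becomes polynomial once we know a single word lying between the scales of $u$ and $w$.

\begin{lemma}[Few Boundaries]\label{L:few}
For each $\mu$--word $c$ there is a set $\mathcal B(c)$ of at most $g^C$ curves with the following property. Let $U$ be a right special word with prefix $c$, let $v$ be a $\mu$--word beginning with $U$ and ending with $wU\neq U$, and let $u\subset U$ be a word containing no copy of $c$. Then $\partial F(w,u)\subset\mathcal B(c)$.
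\end{lemma}

\begin{proof}
Take the last copy of $c$ in $U$ which starts no later than $u$. The shortest subword containing this copy and $u$ contains no other copy of $c$. Extend it to the right until it is a return word to that copy or is right special; one of these happens by the end of $U$. The result is a word $c'$ with $u\subset c'\subset U$. By Lemma~\ref{L:words}(ii), there are at most $2q^2$ possibilities for $c'$ up to translation.

The copies of $c'$ divide the bi-infinite word of the axis of $w$ into copies of return words to $c'$. These are indeed $\mu$--words, since a full period $a_1,\dots,a_m$ of them lies in $v$, between $c'$ and $wc'$. Let $\mathcal R$ be the set of return words to $c'$ which occur. Take the largest $i$ such that all of $\mathcal R$ occurs among $a_i,\dots,a_m$. The union of these contains only one copy of $a_i$, so it is a prefix of a return word to $a_i$. The set $\mathcal R$ is determined by $a_i$, this return word, and $|\mathcal R|$. So there are at most $(2q^2)^3$ possibilities for $\mathcal R$.

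Every subword of the axis with at most $|c'|$ edges lies in a copy of a member of $\mathcal R$. Thus for any $u\subset c'$, the group $H(w,u)$ is generated by those $\delta$ for which $\delta u$ or its reverse lies in a member of $\mathcal R$. In particular, it depends only on $c'$, $\mathcal R$, and $u$.

Finally, fix $c'$ and $\mathcal R$, fix one $w$ giving rise to them, and let $u\subset c'$ vary. Extend $u$ to the left within $c'$ for as long as the set of translates of the axis traversing it is unchanged. This does not change $H(w,u)$, and the extended word is either left special or a prefix of $c'$. So by Lemma~\ref{L:words}(i), the subsurfaces $F(w,u)$ lie in $q+1$ chains, each with fewer than $q$ terms.
\end{proof}

\section{Ladders}

Let $G<\Mod(S)$ be torsion free and purely pseudo-Anosov. Then $G$ acts freely on curves, on nonempty finite sets of curves, and on nontrivial conjugacy classes in $\pi$. All choices depending on such objects will be made $G$--equivariantly. We fix the constants
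\[ \theta=10^{-3},\qquad \eps=10^{-4},\qquad \eta=\eps^3/10 .\]

For each curve $\alpha$, choose a pants decomposition containing $\alpha$, and a multicurve which meets each pair of pants in three arcs joining the three pairs of cuffs. Twisting this multicurve more and more about all the pants curves, we obtain in the limit a maximal lamination $\lambda_\alpha$. Its leaves are the pants curves and finitely many leaves spiraling onto them, and it has $4g-4$ complementary ideal triangles. We call the twisted multicurves {\em approximations} of $\lambda_\alpha$. Each lifted leaf of $\lambda_\alpha$ is a limit of lifts of approximations. The components of an approximation meet $\alpha$ at most twice, and so lie within distance $2$ of it. Let $\mu_\alpha$ be an approximation; we will say how close it should be in Section~\ref{S:selection}.

Fix $D\ge1$. To curves $\alpha,\alpha',\alpha''$ at pairwise distance at most $D$ we now attach a list of curves. Put $\mu=\mu_\alpha$, $T=\mu_{\alpha'}$, and $\mu'=\mu_{\alpha''}$. Choose, depending only on $(\alpha,\alpha')$, a {\em path} from $\mu$ to $T$, meaning a sequence of at most $D+7$ multicurves in which consecutive terms do not cross. An {\em anchor} is either $\mu'$ or a term of the path.

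Given an anchor $a$ and a spike of $\mu$ with respect to $T$, let $b_0$ be the length of the longest prefix of the spike traversed by $a$. Let $b_{k+1}$ be the length of the longest prefix which has a copy disjoint from itself inside the prefix of length $b_k$. In either case the length is taken to be $1$ if there is no such prefix. The prefixes of length $b_k+1$, for $0\le k\le3$, are {\em marked}.

The list $\Lambda(\alpha,\alpha',\alpha'')$ consists of those of the following curves which lie within distance $D+C_0$ of $\alpha$:
\begin{enumerate}[(L1)]
\item the closed leaves of $\lambda_\alpha$ and the components of $\mu$;
\item the curves $w$ for which the $d_w$--distances between $\mu$, $T$, and $\mu'$ are all at least $M$;
\item the curves in $\mathcal B(c)$, for all marked prefixes $c$.
\end{enumerate}
By Proposition~\ref{P:uniform}, we can choose the universal constant $C_0$ so that the distance condition holds for the curves in (L1) and (L2), and for all curves disjoint from a curve given by Lemma~\ref{L:bicorn}. The curves in (L2) are pairwise disjoint. Indeed, if two of them crossed, then by Proposition~\ref{P:uniform}(iii) two of the three multicurves would be less than $M$ apart in one of the two annuli. Therefore
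\begin{equation}\label{E:list}
|\Lambda(\alpha,\alpha',\alpha'')|\le Dg^C .
\end{equation}

In this section and the next, fix curves $\alpha_0,\dots,\alpha_d$ at pairwise distance at most $D$, with $d\le 6g$, and a probability vector $t=(t_0,\dots,t_d)$. Write $\lambda_j$ and $\mu_j$ for $\lambda_{\alpha_j}$ and $\mu_{\alpha_j}$. The {\em mass} of a set of indices is the sum of its $t_j$, and tuples of indices are given the product measure. Let
\[ \phi(\beta)=\text{the mass of }\{(i,k,l)\mid \beta\in\Lambda(\alpha_i,\alpha_k,\alpha_l)\}. \]

A {\em ladder of length $n$} is a sequence of lines $e_0,\dots,e_n$ in which each $e_i$ with $0<i<n$ splits $[e_{i-1},e_{i+1}]$. A multicurve or lamination {\em climbs} the ladder if it traverses $[e_0,e_n]$, and {\em cuts} the ladder if it splits every $[e_{i-1},e_i]$.

\begin{proposition}[Ladders]\label{P:ladder}
There is an $n=n(g,D)\le g^{CD}$ with the following property. If a ladder of length $n$ is climbed by $\mu_j$ for all $j$ in a set $\A$, and cut by $\mu_j$ for all $j$ in a set $\A'$, and both sets have mass at least $\eps$, then $\phi(\beta)\ge\eta$ for some curve $\beta$.
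\end{proposition}

\begin{proof}
By (L1), we may assume that each curve is a component of $\mu_j$ only for a set of $j$ of mass less than $\eta$. We identify indices with their multicurves.

\medskip\noindent{\bf Step 1: choosing a level.}
Fix $T_0\in\A'$. Call a $T_0$--word a {\em rung} if every $T\in\A'$ splits it. Copies and reversed copies of rungs are rungs. Using the lifts of $T_0$ which cut the ladder, we find a $T_0$--word which is traversed by all of $\A$ and contains $\lfloor n/3\rfloor$ disjoint rungs.

We claim that a word traversed by $\A$ which contains $N$ disjoint rungs contains two disjoint copies of a word with $\lfloor N/4q\rfloor$ disjoint rungs. By Lemma~\ref{L:words}(iii), it contains two distinct copies of a word $W$ made of two disjoint parts, each with that many rungs. If these copies overlap, their union has length $|W|+p$, and the translation between them shifts edges by $p$. The shorter of the two parts has a copy at one end of this union, and shifting it by a multiple of $p$ gives a disjoint copy.

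Apply the claim three times. We obtain a word $v$, beginning with a word $U$ and ending with a disjoint copy $wU$, such that $U$ contains four disjoint copies of a word $u$. Define
\[ u=u_0\supset u_1\supset\dots\supset u_{q+1} \]
by removing at each step an initial and a final subword, each containing a rung. Call these data a {\em level}, and construct the next level inside $u_{q+1}$. For a suitable $n\le g^{CD}$ we obtain at least $10(D+7)/\eps^2$ levels.

Say that a pair $(\mu,T)$ {\em spoils} a level if some term of the path from $\mu$ to $T$ traverses $u_{q+1}$ but not $v$. A given multicurve does this for at most one level. So there is a level which is spoiled by a set of pairs of mass at most $\eps^2/10$, and we fix it.

At this level $F(w,u_q)\ne S$. For suppose otherwise, and let $(\mu,T)\in\A\times\A'$. Then $\mu$ traverses $v$ and $T$ does not. By Lemma~\ref{L:nesting} (Nesting), the first term of the path which does not traverse $v$ traverses $u_q$. So all of $\A\times\A'$ would spoil the level.

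Since we removed rungs at each step, for every $T\in\A'$ and $j\le q$ there is a $T$--word $u_j^T$ with
\[ u_{j+1}\subset u_j^T\subset u_j .\]

\medskip\noindent{\bf Step 2: choosing the curve.}
A {\em repeat} is a pair $(U,w)$, where $U=[e,e']$ is any segment and the lines $e,e',we,we'$ are strictly nested in this order. Its {\em size} is the largest number of disjoint copies of $u$ in $U$. It is {\em good} if
\begin{itemize}
\item its size is at least $4$,
\item the multicurves traversing $[e,we']$ have mass at least $\eps/2$, and
\item $F(w,u_q)\ne S$.
\end{itemize}
Step 1 gives a good repeat. For any good repeat, $U$ is traversed by two distinct lifts of the $\mu_j$, so the sizes of good repeats are bounded. From now on let $(U,w)$ be a good repeat of the largest size $s$.

The subsurfaces $F(w,u_0)\subset\dots\subset F(w,u_q)$ are proper, and two consecutive ones agree, say $F=F(w,u_j)=F(w,u_{j+1})$. Then
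\[ F=F(w,u_j^T)\quad\text{for every }T\in\A'. \]
Let $\beta$ be a component of $\partial F$.

\medskip\noindent{\bf Step 3: finding the curve on the lists.}
Consider the pairs $(\mu,T)$ such that $\mu$ traverses $[e,we']$, the axis of $w$ is not a lift of $\mu$, $T\in\A'$, and the pair does not spoil our level. They have mass at least $(\eps/2-\eta)\eps-\eps^2/10>\eps^2/3$. It suffices to show that for each such pair, $\beta$ is listed for a set of third indices of mass at least $\eps/2$.

The lifts of $T$ lying weakly between $e$ and $e'$ form a $T$--word. It contains at least $s-2$ disjoint copies of $u$, since $T$ splits each copy. If $\ell$ is a lift of $\mu$ traversing $[e,we']$, then the distinct lifts $\ell$ and $w^{-1}\ell$ both traverse this word. Extend it in both directions for as long as the set of lifts of $\mu$ traversing it is unchanged. The resulting word $P_0$ is left and right special, and $\ell$ traverses both $P_0$ and $wP_0$.

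Regard $P_0$ as a prefix of a spike. Let $P_{k+1}$ be the shortest prefix of this spike containing a copy of $P_k$ disjoint from $P_k$, if there is one. Call an anchor {\em useful} if it traverses $u$ but not $P_3$. The second condition is vacuous if $P_3$ does not exist.

We claim that there is a useful anchor for a set of third indices of mass at least $\eps/2$. If $P_3$ does not exist, or the multicurves traversing it have mass less than $\eps/2$, then the useful members of $\A$ have mass at least $\eps/2$. Otherwise, $P_3$ ends with a copy $w'P_2$, and $(P_2,w')$ is a repeat of size at least $4(s-2)>s$. It cannot be good, so $F(w',u_q)=S$, and hence $F(w',u_q^T)=S$. By Lemma~\ref{L:nesting} (Nesting), the first term of the path from $\mu$ to $T$ which does not traverse $P_3$ traverses $u_q^T$, and so traverses $u_{q+1}$. The pair does not spoil the level, so this term traverses $u$, and is useful for every third index. This proves the claim.

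Take a useful anchor. By induction, $b_k\ge|P_0|$ if and only if $P_k$ exists and the anchor traverses it. So there is a least $k\le3$ with $b_k<|P_0|$. The marked prefix $c$ of length $b_k+1$ is a prefix of $P_0$, and we claim that $u_j^T$ contains no copy of $c$. If $k=0$, this is because the anchor traverses $u_j^T$ and not $c$. If $k>0$, it is because $P_0$ contains two disjoint copies of $u_j^T$, but no copy of $c$ disjoint from $c$.

Lemma~\ref{L:few} (Few Boundaries) now gives $\beta\in\mathcal B(c)$. Finally, apply Lemma~\ref{L:bicorn} (Bicorns) to a copy of $u_j^T$ in $P_0$ and the next copy or reversed copy along $\ell$. This gives an element of $H(w,u_j^T)$, and hence a curve disjoint from $\beta$. So $\beta$ satisfies the distance condition and is listed.
\end{proof}

\section{Short loops}

Throughout this section we assume:
\begin{equation}\label{E:diffuse}
\text{each curve is a closed leaf of $\lambda_j$ only for a set of $j$ of mass less than $\eta$.}
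\end{equation}
Then each point of $S^1$ is an endpoint of a lifted leaf of $\lambda_j$ only for a set of $j$ of mass less than $\eta$.

A {\em triangle} is a complementary region of the lift of some $\lambda_j$. Let $\tau$ be a triple of distinct points of $S^1$. If no point of $\tau$ is an endpoint of a leaf of $\lambda_j$, then exactly one triangle of $\lambda_j$ has a vertex in each arc of $S^1-\tau$. It is the triangle just beyond the last leaf separating one point of $\tau$ from the other two. We call it the {\em median} $\Delta_j(\tau)$. Note that
\begin{equation}\label{E:move}
\Delta_j(a,b,c)=\Delta_j(a',b,c)\quad\text{if a leaf of $\lambda_j$ separates $\{a,a'\}$ from $\{b,c\}$,}
\end{equation}
provided both medians are defined. The {\em agreement} of $\tau$ and $\tau'$ is the mass of the set of $j$ for which $\Delta_j(\tau)$ and $\Delta_j(\tau')$ are defined and equal.

Let $r_0$ be the least integer with $2^{r_0}>12g(6g+1)$, and let $r=2r_0+6$. For a nontrivial $\gamma\in\pi$, let $\psi(\gamma)$ be the largest number $x$ for which there are triples
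\[ \tau_0,\tau_1,\dots,\tau_r=\gamma\tau_0 \]
such that consecutive ones have agreement at least $x$. This depends only on the conjugacy class of $\gamma$.

There are two obstructions to counting such loops. To describe them, let $w\in\pi$ represent a simple closed curve, with axis $A$. Let $h\colon S^1\to[-\infty,\infty]$ be projection to $A$, scaled so that $w$ adds $1$. The {\em twist} of a line crossing $A$ is the value of $h$ at its left endpoint minus the value at its right endpoint. If $w$ is not a closed leaf of $\lambda_j$, let $\tw_j$ be the twist of some leaf crossing $A$; all such twists agree to within $1$. A {\em witness} for $t$ is one of the following.
\begin{enumerate}[(W1)]
\item A ladder of length $n=n(g,D)$, and two sets of mass at least $\eps$ whose laminations respectively climb it and cut it.
\item A curve $w$, and three sets of mass at least $\eps$, such that values of $\tw_j$ from different sets differ by at least $M'=M+10$.
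\end{enumerate}

\begin{proposition}[Short Loops]\label{P:loops}
Some $\gamma$ has $\psi(\gamma)\ge1/30$. If $t$ has no witness, then at most $\exp(CD\log^2 g)$ conjugacy classes have $\psi(\gamma)\ge1/60$.
\end{proposition}

The count requires two lemmas. Say that a median of $\tau$ is {\em typical at $\tau$} if each of its vertices cuts its arc of $S^1-\tau$ into two open arcs, each containing a vertex of $\Delta_k(\tau)$ for a set of $k$ of mass at least $\theta$. The indices with atypical medians have mass at most $6(\theta+\eta)$. Two triangles are {\em neighbors} if they share no vertex and are typical at a common triple.

\begin{lemma}[Twisting]\label{L:twist}
Suppose $t$ has no witness. Then there is a $k_0\le Cn$ such that, for all triangles $\Delta,\Delta'$ and every $w$ representing a simple closed curve, at most $k_0$ of the triangles $w^i\Delta'$ are neighbors of $\Delta$.
\end{lemma}

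\begin{proof}
Let $a$ and $a'$ be the least numbers for which $\{\tw_j\le a\}$ and $\{\tw_j\le a'\}$ have mass at least $\eps$ and $4\eps$, respectively. Let $b$ be the greatest number for which $\{\tw_j\ge b\}$ has mass at least $4\eps$. Put $L=(M'+2)(n+2)$.

Suppose $b-a'>L$. As there is no witness (W2), the set $\{a+M'<\tw_j\le a'\}$ has mass less than $\eps$, so $\{a\le\tw_j\le a+M'\}$ has mass at least $\eps$. Take a line $e$ of twist $a$, and consider the ladder $e_i=w^{(M'+2)i}e$. Translating leaves by powers of $w$, we see that it is cut by the laminations with $a\le\tw_j\le a+M'$ and climbed by those with $\tw_j\ge b$. This is a witness (W1), a contradiction.

So $b-a'\le L$. The complement of $\mathcal K=\{j\mid a'\le\tw_j\le b\}$ has mass less than $8\eps+\eta<\theta$. Subtract $a'$ from $h$ on the left side of $A$. For $j\in\mathcal K$, the values of $h$ at the two ends of any leaf of $\lambda_j$ now differ by at most $L+1$. For leaves not crossing $A$, this is because they do not cross their $w$--translates.

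Let $\pos$ of a triple or triangle be the middle one of its three values of $h$. The sets $\{h>x\}$ and $\{h<x\}$ are arcs, and an arc containing two points of $\tau$ contains a vertex of each median. Hence for $j\in\mathcal K$, all vertices of $\Delta_j(\tau)$ have $h$ within $L+1$ of $\pos(\tau)$.

Now let $\Delta$ be typical at $\tau$. If two of its vertices lay in $\{h>\pos(\tau)+L+1\}$, then this arc would contain one of the six arcs in the definition of typicality. That arc contains no vertex of a median from $\mathcal K$, a contradiction. Arguing symmetrically, we get $|\pos(\Delta)-\pos(\tau)|\le L+1$. So neighbors have positions within $2L+2$ of each other. Since $\pos(w^i\Delta')=\pos(\Delta')+i$, the lemma follows.
\end{proof}

\begin{lemma}[Few Neighbors]\label{L:neighbors}
If $t$ has no witness, then a triangle has at most $Cn^3$ neighbors in each $\pi$--orbit.
\end{lemma}

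\begin{proof}
Fix triangles $\Delta$ and $\Delta'$. At most one translate of $\Delta'$ has vertices alternating with those of $\Delta$. Let $\gamma\Delta'$ be any other neighbor, with both triangles typical at $\tau$. We can label $\tau=\{a,b,c\}$, $\Delta=(x,y,z)$, and $\Delta'=(x',y',z')$ so that the circular order, in one of the two directions, is
\[ a,\ \gamma z',\ x,\ b,\ y,\ \gamma y',\ c,\ \gamma x',\ z .\]
There are boundedly many ways to label the triangles. So it suffices to bound the number $K$ of elements $\gamma_i$ with a given labeling. We assume $K>Cn^3$ and construct a witness.

\medskip\noindent{\bf Step 1: two sets of laminations.}
Let $\ell$ be the line from $y$ to $z$, and let $e^-$ and $e^+$ be the lines joining $z'$ to $y'$ and $x'$. Then $\ell$ crosses $\gamma_ie^-$ and then $\gamma_ie^+$. We picture $z'$ at the top, and the arc $(y',x')$ not containing $z'$ at the bottom.

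By typicality at $x$, a set of laminations of mass at least $\theta$ have a leaf from $(x,b)$ to $(c,a)$. Such a leaf starts in $(x,y)$ and crosses $\gamma_ie^-$. Let $\A$ be this set for the index whose line $\gamma_ie^-$ comes last along $\ell$. Each member of $\A$ then has a leaf crossing all of the $\gamma_ie^-$.

Similarly, by typicality at $\gamma_ix'$, a set of mass at least $\theta$ have a leaf which starts in $(y',x')$ and crosses $\gamma_i^{-1}\ell$. Let $f$ be the highest of the lines $\gamma_i^{-1}\ell$, let $\A'$ be the corresponding set, and discard that index. Thus $\ell$ passes below each of the lines $\gamma_if$.

These are finitely many open conditions. So we may replace $\ell$ and $f$ by nearby lifts of an approximation $\mu$, and $e^\pm$ by nearby lifts of an approximation $T$, keeping all of them and keeping distinct lines distinct.

Call a $T$--word a {\em rung} if every lamination in $\A'$ splits it. If a lift $\ell'$ of $\mu$ crosses $\gamma e^\pm$ below $\gamma f$, then the edges common to $\ell'$ and $\gamma f$, together with one more edge of $\ell'$ at each end, form a rung. Indeed, the two extra edges lie below $\gamma f$, one before $\gamma e^-$ and one after $\gamma e^+$. They are separated by any line which starts between the lower ends of $\gamma e^\pm$ and crosses $\gamma f$.

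Number the edges along $\ell$ consecutively, let $p_i$ be the number of $\gamma_ie^-$, and let $\sigma$ be the word spanned by the $p_i$. All of $\A$ traverses $\sigma$. So it suffices to find $n$ disjoint rungs in $\sigma$, as these give a witness (W1).

\medskip\noindent{\bf Step 2: spacing.}
Number the edges along $f$ so that $e^-$ has number $0$, and write $f[0,m]$ for the word formed by edges $0,\dots,m$. Let $R_i$ be the word of edges common to $\ell$ and $\gamma_if$. The subwords $\gamma_i^{-1}R_i$ of $f$ are nested, since the lines $\gamma_i^{-1}\ell$ are disjoint and lie below $f$. Put $\kappa=6k_0+1$. We claim:
\begin{equation}\label{E:spacing}
\text{if $W\subset\gamma_i^{-1}R_i$ for $\kappa$ indices $i$, then two of their $p_i$ differ by more than $|W|$.}
\end{equation}
Otherwise, more than $k_0$ of these $p_i$ lie within $|W|/6$ of each other. If $p_j$ is the least of them, the nontrivial elements $\gamma_i\gamma_j^{-1}$ are periods of $\gamma_jW$. By Lemma~\ref{L:periods} (Periods), they are powers of one simple element. This contradicts Lemma~\ref{L:twist} (Twisting).

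\medskip\noindent{\bf Step 3: finding rungs.}
Each $R_i$, extended by an edge at both ends, is a rung. If $\sigma$ does not contain $n$ disjoint ones, then some $n+1$ edges of $\sigma$ meet them all. So there is an edge $p_*$ of $\sigma$ lying in at least $(K-1)/(3n+3)$ of the $R_i$. The argument is symmetric in the two directions along $\ell$, so we may assume that half of these have $p_i\le p_*$. Relabel them so that $a_i=p_*-p_i$ is increasing. Since $K>Cn^3$, there are more than $(n+5)\kappa$ of them. We have $\gamma_if[0,a_i]\subset R_i\cap\sigma$, and \eqref{E:spacing} gives
\begin{equation}\label{E:double}
a_{l+\kappa}>2a_l+1 .
\end{equation}

Set $i=\kappa+1$ and $s=i+3\kappa$. If $R_1,\dots,R_\kappa$ all contained $p_i$, then each would have more than $a_i$ edges, and \eqref{E:spacing} would fail for the shortest. So some $R_j$ with $j\le\kappa$ misses $p_i$. The lines $\gamma_if$ and $\gamma_jf$ both cross the edge $p_*$ above $\ell$. As $R_j\not\supset R_i$, the line $\gamma_if$ is the lower one, and so it crosses $\gamma_je^\pm$ below $\gamma_jf$. This gives a rung on $\gamma_if$. It starts no earlier than $p_i$, because $\gamma_if$ agrees with $\ell$ from $p_i$ to $p_*$.

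If this rung lies in $\gamma_if[0,a_s]$, then each word $\gamma_lf[0,a_s]$ with $l\ge s$ contains a rung and lies in $\sigma$. By \eqref{E:double}, those with $l=s,s+\kappa,\dots,s+(n-1)\kappa$ are disjoint, and we are done.

Otherwise, $\rho=\gamma_i^{-1}\gamma_j$ is a period of $f[0,a_s]$ of length at most $a_i<a_s/8$. By Lemma~\ref{L:periods}, it is a power of a simple element $w$. For $i<l\le s$, the element $\gamma_s^{-1}\gamma_l$ takes $f[0,a_l]$ to a suffix of $f[0,a_s]$. It commutes with $\rho$, since the two products agree on edges $0$ and $1$. So these $3\kappa$ elements $\gamma_l$ lie in the coset $\langle\gamma_sw\gamma_s^{-1}\rangle\gamma_s$, contradicting Lemma~\ref{L:twist} (Twisting).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:loops}]
Let $\tau=(a,b,c)$ be a triple avoiding all endpoints of leaves, and write $\Delta_k(\tau)=(x_k,y_k,z_k)$ with $x_k\in(a,b)$, $y_k\in(b,c)$, and $z_k\in(c,a)$. Order each arc from its first endpoint to its second. Since $6(1/10+\eta)<1$, one of these medians $(x,y,z)$ has mass at least $1/10$ strictly on each side of each of its vertices. Consider the two sequences
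\begin{gather*}
(a,b,c),\ (a,y,c),\ (x,y,c),\ (x,y,z),\\
(a,b,c),\ (a,b,y),\ (z,b,y),\ (z,x,y).
\end{gather*}
By \eqref{E:move}, the three steps of the first preserve the $k$th median when $y_k>y$, when $x_k>x$, and when both $x_k<x$ and $y_k>y$, respectively. Those of the second do so when $y_k<y$, when $z_k<z$, and when both $x_k<x$ and $y_k<y$. Here we ignore a set of $k$ of mass less than $3\eta$. So in one of the two sequences all agreements are at least $1/30$.

Next choose $b'\in(b,c)$, not an endpoint of a leaf, with the $y_k$ having mass at least $1/3$ on each side of it. Then $\tau$ has agreement at least $1/3$ with both $(a,b,b')$ and $(a,b',c)$. Repeating this $r_0$ times divides $(b,c)$ into $2^{r_0}$ disjoint arcs. By the previous paragraph, each arc contains a vertex of a triangle whose vertex set is joined to $\tau$ in $r_0+3$ steps of agreement at least $1/30$. A triangle serves at most three arcs, and there are fewer than $4g(6g+1)$ orbits of triangles. So two distinct triangles obtained in this way differ by some $\gamma\in\pi$, and $\psi(\gamma)\ge1/30$.

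Now suppose there is no witness, and let $\tau_0,\dots,\tau_r=\gamma\tau_0$ have agreements at least $1/60$. Since $12(\theta+\eta)+6\eta<1/60$, we can successively choose triangles $\Delta_1,\dots,\Delta_r$ so that $\Delta_i$ is typical at both $\tau_{i-1}$ and $\tau_i$, and so that consecutive terms of
\[ \Delta_1,\dots,\Delta_r,\gamma\Delta_1 \]
share no vertex. Consecutive terms are then neighbors, and the sequence determines $\gamma$. By Lemma~\ref{L:neighbors} (Few Neighbors), the number of such sequences up to translation is at most $(Cg^2n^3)^{r+1}\le\exp(CD\log^2g)$.
\end{proof}

\section{Choosing a curve}\label{S:selection}

Let $X$ be the full simplex on the set of curves, so that its points are the finitely supported probability measures on curves. By a {\em complex of mesh $D$} we mean a $G$--invariant subcomplex of $X$ with finitely many orbits of simplices, each of diameter at most $D$ in $\CC(S)$. On a simplex we use the coordinates $t_1,t_2,\dots$, with partial derivatives $\partial_j$.

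\begin{proposition}[Stable Selection]\label{P:selection}
Let $K$ be a complex of mesh $D\geq 1$ and dimension at most $6g$. There is an equivariant map $t\mapsto m_t$ from $K$ to a complex of mesh $C(D+\log g)$ which is Lipschitz on each simplex and satisfies, almost everywhere on each simplex,
\[ \sum_\beta\max_j|\partial_jm_t(\beta)|\le CD\log^2g .\]
\end{proposition}

\begin{proof}
We first choose the approximations. Take one simplex from each orbit. For each pair or triple of sets of its vertices which occurs in a witness for some $t$, fix one such witness. This gives finitely many open conditions on lifted leaves. Choose the $\mu_\alpha$ close enough that they climb and cut the same chosen ladders as the $\lambda_\alpha$, and have $d_w$--distances at least $M$ in the chosen witnesses (W2). By Proposition~\ref{P:ladder} (Ladders), (L1), and (L2), we conclude:
\begin{equation}\label{E:dichotomy}
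\text{if $\phi(\beta)<\eta$ for all $\beta$, then \eqref{E:diffuse} holds and $t$ has no witness.}
\end{equation}

The {\em candidates} are the elements of the disjoint union of the set of curves and the set of nontrivial conjugacy classes in $\pi$. Give them the scores
\[ f_t(\beta)=3\phi(\beta)/\eta,\qquad f_t(\gamma)=\min\{2,\,60\,\psi(\gamma)\}, \]
and let $f^*_t$ be the best score. (The definition of $\psi$ makes sense without \eqref{E:diffuse}.) Scores are equivariant and compatible with passing to faces. The scores and $f_t^*$ have partial derivatives bounded by a universal constant, since $\psi$ is a maximum of minima of masses, and $\phi$ is the mass of a set of triples.

By \eqref{E:dichotomy} and Proposition~\ref{P:loops} (Short Loops), we always have $f^*_t\ge2$. Call a candidate {\em active} if its score exceeds $f^*_t-1$. An active curve has $\phi>\eta/3$, so by \eqref{E:list} there are at most $Dg^C$ of them. If a conjugacy class is active, then it has $\psi>1/60$, and also $f^*_t<3$, so that \eqref{E:dichotomy} applies. Hence the number of active candidates is at most $e^N$, for an integer $2\le N\le CD\log^2g$ independent of $t$. Only finitely many candidates are ever active on a given simplex, because the set $\{\psi\ge1/60\}$ depends only on which sets of indices have mass at least $1/60$.

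Give a candidate $a$ the weight $W_a=\max\{0,1+f_t(a)-f_t^*\}^N$, and let $W=\sum W_a\ge1$. By H\"older's inequality,
\[ \sum_a\max_j|\partial_jW_a|\le CN\sum_aW_a^{1-1/N}\le CN\,e\,W^{1-1/N}\le CNW .\]
So the probability measure $W_a/W$ satisfies the required estimate.

It remains to replace conjugacy classes by curves. For one class $\gamma$ in each $G$--orbit, let $\beta(\gamma)$ be the curve given by an embedded subloop of its closed geodesic. Extend equivariantly, so that every $\beta(\gamma)$ is such a subloop in some hyperbolic metric. Let $m_t$ be the push-forward of our measure. This preserves the estimate.

To bound the mesh, work in a simplex with vertex $T=\alpha_0$. Active curves lie within $2D+C_0$ of $T$. If $\gamma$ is active, then there is a $\gamma$--invariant path in $\mathbb H^2$ made of $r$ geodesic arcs per period, each inside a triangle. This is because any two medians of a triple intersect. The lifts of $T$ crossing one of these arcs all cross sides of its triangle. So they are covered by three words or single edges, each traversed by a leaf, and hence by some approximation. Every lift of $T$ crossing the axis of $\gamma$ crosses the path. Therefore the edges crossed by the subloop are covered by $6r$ such words, and Lemma~\ref{L:polygon} (Polygons) gives $d_S(\beta(\gamma),T)\le D+C\log g$.
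\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

Fix $d\le 6g$. We use oriented simplicial chains with integer coefficients, in degrees at most $d$. Consider simplicial complexes on which $G$ acts freely with finitely many orbits of simplices. A {\em random chain map} between two of these is a random variable whose values are chain maps taking vertices to vertices, whose law is $G$--invariant, and which sends each simplex into a fixed finite subcomplex. Its {\em norm} is the maximum, over $d$--simplices, of the expected $\ell^1$--norm of the image. Norms are submultiplicative under composition of independent random chain maps.

\begin{lemma}[Rounding]\label{L:rounding}
From any complex of mesh $D$ there is a random chain map to a complex of mesh $C(D+\log g)$, of norm at most $(CD\log^2g/\sqrt d)^d$.
\end{lemma}

\begin{proof}
Let $m\colon K\to L$ be the map given by Proposition~\ref{P:selection} (Stable Selection) on the $d$--skeleton $K$, and let $B$ be its derivative bound. Give the vertices $\beta$ of $L$ independent exponential random variables $E_\beta$ of mean $1$. Let $Y^k\subset L$ be the set of measures $x$ for which at most $k+1$ vertices maximize $x(\beta)/E_\beta$. Rescaling coordinates identifies $Y^k$ with the complement of the dual cells of codimension greater than $k$. So $Y^k$ deformation retracts to the $k$--skeleton, and $H_k(Y^k,Y^{k-1})=C_k(L)$.

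Since $m$ is Lipschitz, it almost surely maps the $k$--skeleton of $K$ into $Y^k$ for every $k$. It therefore induces a random chain map. In the image of a $d$--simplex $\sigma$, the coefficient of the simplex with vertex set $A$ is a degree. It is almost surely bounded in absolute value by the number of pairs $(t,s)\in\sigma\times(0,\infty)$ such that
\[ E_\beta=s\,m_t(\beta)\ \text{ for }\beta\in A,\qquad E_\beta\ge s\,m_t(\beta)\ \text{ for }\beta\notin A .\]
By the area formula, the expected number of such pairs is
\[ \int_0^\infty s^de^{-s}\,ds\int_\sigma\big|\det\big(m_t(\beta),\partial_1m_t(\beta),\dots,\partial_dm_t(\beta)\big)_{\beta\in A}\big|\,dt .\]
The first integral is $d!$. Expand the determinant along its first column, sum over $A$, and apply Hadamard's inequality. The expected norm of the image of $\sigma$ is at most
\[ \int_\sigma\sum_{\beta_1,\dots,\beta_d}|\det(\partial_jm_t(\beta_i))|\,dt\le\frac{(B\sqrt d)^d}{d!}\le\Big(\frac{eB}{\sqrt d}\Big)^d. \qedhere\]
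\end{proof}

\begin{lemma}[Reducing Mesh]\label{L:mesh}
There is a universal $D_0$ such that every complex of mesh $D\ge1$ has an equivariant chain map to a complex of mesh $D_0$, fixing vertices, of norm at most $((d+1)^3D)^d$.
\end{lemma}

\begin{proof}
We keep count in Rips's argument \cite[Chapter III.$\Gamma$.3]{BH}. By Proposition~\ref{P:uniform}(i), that argument gives a universal $D_0$ with the following property. Given a base vertex $x$ and a finite subcomplex of $X$ with simplices of diameter at most $D_0$, a vertex farthest from $x$ can be moved strictly closer to $x$, so that the homotopy also uses simplices of diameter at most $D_0$. In contracting a reduced $(k-1)$--cycle $z$ supported within distance $R$ of $x$, each simplex is moved at most $kR$ times, and each move sweeps out at most one $k$--simplex. So $z$ bounds a chain of norm at most $kR\|z\|_1$ in the same ball.

Define the chain map by induction on $k$. On one $k$--simplex from each orbit, fill in the image of the boundary, using a vertex of the simplex as $x$. We may take $R=kD$, so the norm grows by a factor of at most $k^2(k+1)D$ in degree $k$.
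\end{proof}

We can now prove the

\begin{theorem:main}
There is a universal constant $C$ such that the following hold for every $S$ and every $G<\Mod(S)$.
\begin{enumerate}
\item If $G$ is convex cocompact, then $\vcd(G)\le C(\log\xi(S))^7$.
\item If $G$ is purely pseudo-Anosov, then the Gromov $\ell^1$--seminorm vanishes on $H_d(G;\R)$ for all $d>C(\log \xi(S))^7$.
\end{enumerate}
\end{theorem:main}

\begin{proof}
Both conclusions pass from a finite index subgroup to $G$, the second by transfer. If $S$ has punctures, take a cover of degree at most $6$ which is ramified at every point over a puncture, and fill in the punctures. This gives a closed surface of genus at most $C\xi(S)$, and an isometric embedding of Teichm\"uller spaces (see \cite{LS}). A finite index subgroup of $G$ lifts isomorphically, and the lift is convex cocompact or purely pseudo-Anosov if $G$ is. So we may assume that $S$ is closed and that $G$ is torsion free and purely pseudo-Anosov. Since $G$ acts freely on Teichm\"uller space, we need only consider degrees $d\le6g$.

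Suppose $d>C_1(\log g)^7$, where $C_1$ is a large universal constant. Start with any complex of mesh $D_0$, and apply Lemma~\ref{L:rounding} (Rounding) seventy times. All the meshes are at most $C\log g$. So if $C_1$ is large enough, each of the seventy maps has norm at most
\[ (C\log^3g/\sqrt d)^d\le d^{-d/14}. \]
Now apply Lemma~\ref{L:mesh} (Reducing Mesh). The composition is a random chain map to a complex of mesh $D_0$, of norm at most
\[ \big(d^{-5}(d+1)^3C\log g\big)^d\le\tfrac12 .\]
Iterating, after one initial use of Lemma~\ref{L:mesh}, we conclude that {\em every complex of finite mesh has random chain maps of arbitrarily small norm to complexes of mesh $D_0$.}

To prove (2), note that $X$ is contractible and $G$ acts freely on it. So the homology of $G$ and its seminorm are computed by the coinvariants of $C_*(X;\R)$. Any $d$--cycle is supported in a complex of finite mesh. The expectation of one of our random chain maps is an equivariant, augmentation preserving chain map from this complex to $X$, and so is equivariantly chain homotopic to the inclusion. It takes the cycle to a homologous cycle of arbitrarily small norm.

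To prove (1), suppose $G$ is convex cocompact. Then $G$ is hyperbolic, and an orbit in $\CC(S)$ is quasi-isometrically embedded and quasi-convex. An equivariant closest point projection to this orbit takes sets of diameter $D_0$ to subsets of $G$ of bounded diameter. Let $P$ be a contractible Rips complex for $G$ whose parameter exceeds this bound. Compose the orbit map, one of our random chain maps, and the projection. This gives random chain maps $\Phi$ from $P$ to itself of arbitrarily small norm.

Let $\omega$ be a finitely supported $d$--cocycle on $P$. By invariance of the law of $\Phi$, the expected number of $d$--simplices whose image meets the support of $\omega$ is at most
\[ |\operatorname{supp}\omega|\cdot(\text{number of orbits of $d$--simplices})\cdot(\text{norm of }\Phi). \]
When this is less than $1$, some value of $\Phi$ has $\omega\circ\Phi=0$. This chain map moves simplices a bounded distance. Since $P$ is contractible and cocompact, it is chain homotopic to the identity by a homotopy which also moves simplices a bounded distance. Hence $\omega$ is the coboundary of a finitely supported cochain.

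Therefore $H^d(G;\Z G)=H^d_c(P;\Z)=0$ for all $d>C_1(\log g)^7$. As $G$ has a finite classifying space, its cohomological dimension is the largest $d$ for which this group is nonzero \cite[Chapter VIII]{Brown}. This completes the proof.
\end{proof}

\end{document}
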